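# The space of rational curves on a variety with log terminal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare based holomorphic maps from $S^2$ to a singular projective variety $X$ with based continuous maps. If $X$ is rationally connected and has log terminal singularities, the two spaces become weakly homotopy equivalent after stabilization. This applies to all log terminal Fano varieties and all projective toric varieties. For a rationally connected variety with arbitrary singularities, we identify the stabilized space with the double loop space of a space of holomorphic discs. The minimal model program shows that this disc space has the homology of $X$ in the log terminal case. For log canonical singularities the comparison can fail.

---

Let $X$ be an irreducible complex projective variety of dimension $n\ge1$, with a fixed embedding and a basepoint $*$. We write $\mathrm{Hol}^*_d(S^2,X)$ for the space of holomorphic maps $f$ of degree $d$ from $S^2=\mathbf C\cup\infty$ to $X$ with $f(\infty)=*$. It is a subspace of the space $\mathrm{Map}^*_d(S^2,X)\subset\Omega^2X$ of continuous maps of that degree. The problem is to decide how much of the topology of the larger space is carried by rational curves.

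For $X=\mathbf CP^n$, Segal [Se] proved that the inclusion is a homotopy equivalence in a range which grows with $d$. Similar theorems, in homotopy or homology, followed for flag manifolds [BHMM], smooth toric varieties [Gu1, Gu2] and quartic del Pezzo surfaces [DLTT], among others. Cohen, Jones and Segal [CJS] proposed a stable form of the comparison, in which one passes to a limit by gluing on rational curves. Some such modification is needed, since the unstabilized statement fails on a smooth cubic threefold [Be, Example 1.1.5]. Recently Beraldo [Be] proved a stable comparison theorem for all smooth rationally connected varieties.

In [Gu1], Guest asked how far the comparison extends, for varieties as well as for manifolds. He proved it for certain singular toric varieties, using a toric resolution. For general singular $X$, a resolution $Y\to X$ does not settle the question. It induces a continuous bijection between the spaces of based rational curves, yet $\Omega^2Y$ and $\Omega^2X$ are quite different. We shall answer the stable form of Guest's question for rationally connected varieties with arbitrary singularities.

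We first recall some terminology. We call $X$ *rationally connected* if two general points of a resolution lie on a rational curve. A normal variety $W$ is of *klt type* if $(W,\Delta)$ is Kawamata log terminal for some effective $\mathbf Q$-divisor $\Delta$ (see [KM]). Quotient, toric and canonical singularities are of this type. Log terminal Fano varieties are rationally connected [Zh, HM].

For rationally connected $X$ and a general basepoint, we shall construct a based rational curve $\alpha$, of degree $m>0$, and gluing maps
$$\sigma_N:\mathrm{Hol}^*_d(S^2,X)\to\mathrm{Hol}^*_{d+Nm}(S^2,X).$$
These are defined up to homotopy once $N$ exceeds a fixed multiple of $d$. The map $\sigma_N$ inserts $N$ small copies of $\alpha$ near the basepoint. On the underlying continuous maps it is loop sum with $N\alpha$, which is a homotopy equivalence. Hence the mapping telescope $\mathrm{Hol}^*_{d,\infty}(S^2,X)$ of successive maps $\sigma_{N_1},\sigma_{N_2},\dots$ maps to $\mathrm{Map}^*_d(S^2,X)$. The following theorems hold for every sequence $N_1,N_2,\dots$ which increases sufficiently rapidly.

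**Theorem 1.** *Let $X$ be a rationally connected projective variety of klt type, with a general basepoint. Then*
$$\mathrm{Hol}^*_{d,\infty}(S^2,X)\to\mathrm{Map}^*_d(S^2,X)$$
*is a weak homotopy equivalence.*

Thus any family of continuous spheres over a finite complex can be made holomorphic after adding copies of $\alpha$, and so can any homotopy between holomorphic families.

The proof divides into a global and a local statement. For an irreducible variety $W$, let $\mathcal D(W)$ be the space of holomorphic maps from the unit disc to $W$ whose image is not contained in the singular locus. Let $\mathrm{ev}:\mathcal D(W)\to W$ be evaluation at $0$.

**Theorem 2.** *Let $X$ be any rationally connected projective variety, with a general basepoint. Then $\mathcal D(X)$ is simply connected, and $\mathrm{Hol}^*_{d,\infty}(S^2,X)$ is weakly equivalent to the degree $d$ part of $\Omega^2\mathcal D(X)$. Under this equivalence the map to $\Omega^2X$ is $\Omega^2\mathrm{ev}$.*

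**Theorem 3.** *If $W$ is of klt type, then $\mathrm{ev}:\mathcal D(W)\to W$ induces an isomorphism in integral homology.*

Theorem 1 follows by Whitehead's theorem. Indeed, $X$ is simply connected, because it is normal and has a simply connected resolution.

For Theorem 2 we use maps which are holomorphic only near the points where they meet a certain hypersurface. These play the role of the labelled configurations of [Gu1], and the scanning method of [Se, MS] applies to them. We make them holomorphic by grafting many small rational curves. This idea goes back to Donaldson [Do] and Gournay [Go] and was developed for smooth targets in [DGX, HW, Be]. In particular, the form of Proposition 7 and the transport of curves from the basepoint have counterparts in [Be].

For Theorem 3 we degenerate discs into rational curves in the fibres of a resolution, and study the resulting versions of Gaitsgory's spaces of rational maps [Ga]. Our use of the minimal model program follows the work of de Fernex, Kollár and Xu on dual complexes [dFKX]; see [Bu] for related invariance results for varieties of klt type.

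---

We begin the proof of Theorem 2 by choosing the curves to be grafted. Fix a projective resolution $Y\to X$. We use the standard deformation theory of free and very free curves [Ko1, II.3, II.7, IV.3]. The irreducibility argument below is Kollár's (cf. [Ko2]).

**Lemma 4.** *Some component $\mathcal B_0$ of the space of very free maps $g:S^2\to Y$ has the following properties. Its members have positive degree on every prime divisor, and the general fibre of $g\mapsto g(\infty)$ is irreducible.*

*Proof.* The deformations of a very free curve fixing one point sweep out a dense open set. So the curve has degree zero on only finitely many prime divisors. Attach free curves meeting these and smooth. This gives the first property.

Suppose that the resulting family has $r>1$ components over a general point $y$. Attach one curve from each to a constant sphere at $y$ carrying the marked point. These stable maps are unobstructed and form a family with irreducible general fibre over $Y$. This family gives a rational section of the Stein factorization of evaluation on the component containing it. That factorization is therefore trivial, and we take the very free curves in this component. ∎

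Choose linear forms $x_0,\dots,x_n$ with no common zero on $X$, and a homogeneous polynomial $h(x_0,\dots,x_n)$ divisible by $x_0$. Put
$$X^\circ=\{h\neq0\},\qquad p=(x_1/x_0,\dots,x_n/x_0):X^\circ\to\mathbf C^n.$$
We may assume that $p$ is étale and that $Y\to X$ is an isomorphism over $X^\circ$. Let $\mathcal B$ consist of the $g\in\mathcal B_0$ with $g(\infty)\in X^\circ$. The *residue* of $g$ is the vector $v$ in
$$pg(w)=pg(\infty)+v/w+\cdots.$$
Since $g$ is very free, $(g(\infty),v)$ can be varied arbitrarily to first order.

Algebraic maps are generically locally trivial in the classical topology. So, after enlarging $h$, we may assume that $\mathcal B\to X^\circ$ is a fibre bundle with connected fibre. We may also assume that the $n$-tuples of curves with a common value at $\infty$ and independent residues form a fibre bundle over $X^\circ$.

The basepoint is any point $*\in X^\circ$, and $\alpha$ is a general member of the fibre $\mathcal B_*$. It meets every component of $Y\setminus X^\circ$, always transversally and at smooth points of this divisor.

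For later use we treat a second target along with $X$. Let $\hat X$ be the affine cone. A map to the quotient $X^+=[\hat X/\mathbf C^*]$ is given locally by a map $\hat u$ to $\hat X$, up to multiplication by nowhere vanishing functions. Maps to $X$ are those for which $\hat u$ has no zeros. Thus $\mathrm{Hol}^*_d(S^2,X^+)$ is the space of polynomial maps $\mathbf C\to\hat X$ with leading term $z^d\hat *$, where $\hat*$ is a fixed lift of $*$. Until the end of the proof of Theorem 2, the target is either $X$ or $X^+$, and we write simply $\mathrm{Hol}_d$.

The zeros of $h(\hat u)$ are the *special points* of $u$. A continuous family $u_s(z)$, with $s$ in a compact polyhedron, is *hybrid* if the following hold:

- the special points of each $u_s$ are discrete;
- near each special point $(s,z)$, the family has a representative $\hat u$ which is holomorphic in $z$.

Spaces of hybrid maps are defined by these families; formally, they are the corresponding singular simplicial sets. Let $\mathrm{Hyb}=\coprod\mathrm{Hyb}_d$ be the space of based hybrid spheres. Let $S$ be the operation of inserting $\alpha$ near $\infty$, and let $\mathrm{Hyb}_\infty$ be its telescope.

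For $u\in\mathrm{Hyb}_d$, let $q$ be the monic polynomial with the same zeros and multiplicities as $h(\hat u)$. Its degree is $\nu=d\deg h$.

We need a way to deform $u$ across the singularities of $X$. Replace $h$ by a power, so that the vector fields $h\,\partial/\partial x_i$ are regular on $\hat X$. For $x\in\hat X$ and small $\eta\in\mathbf C^n$, consider the path in $\mathbf C^{n+1}$ given by
$$x^\tau=\bigl(x_0,\ x_i+\tau x_0h(x)\eta_i\bigr),\qquad 0\le\tau\le1.$$
The quotient $h(x^\tau)/h(x)$ is a polynomial which equals $1$ at $\eta=0$. So the path lifts to $\hat X$ by integrating the holomorphic vector field
$$x_0\,\frac{h(x)}{h(x^\tau)}\sum_i\eta_i\,h\frac\partial{\partial x_i}.$$

Now let $\psi$ be a small continuous $\mathbf C^n$-valued function which, on a fixed neighbourhood of the special points, is holomorphic and divisible by $q$. Taking $\eta=\psi/h(\hat u)$ there, and inverting $p$ elsewhere, we obtain a hybrid map $u\oplus\psi$ with
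$$p(u\oplus\psi)=pu+\psi .$$

The grafted curves will be deformed in $Y$ instead. Call $g\in\mathcal B$ *normalized* if it sends $\{|w|\ge1\}$ into a $p$-coordinate ball centred at $g(\infty)$ whose fourfold enlargement still exists in $X^\circ$. Any compact family becomes normalized after rescaling $w$.

A holomorphic map $f:\{|w|\le2\}\to Y$ close to such a $g$ has a Laurent decomposition
$$pf=pg(\infty)+k+L\qquad(1\le|w|\le2).$$
Here the *regular part* $k$ is holomorphic on $|w|<2$, and the *tail* $L$ is holomorphic on $|w|>1$ with $L(\infty)=0$.

**Lemma 5.** *Let $g$ range over a compact set of normalized curves. There is $\varepsilon_0>0$ such that, for $\|k\|,|a|<\varepsilon_0$, there is a disc $f_{g,k,a}$ with regular part $k$ and tail $(v+a)/w+O(w^{-2})$. It is holomorphic in $(k,a)$ and continuous in $g$, and $f_{g,0,0}=g$.*

*Proof.* Holomorphic discs continuous up to the boundary form a complex Banach manifold [Fo]. Consider the map sending a disc to its regular part and the residue of its tail. By Čech theory, its derivative at $g$ has kernel $H^0(g^*TY(-2\infty))$ and cokernel $H^1(g^*TY(-2\infty))=0$.

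Require in addition that the change in the tail be orthogonal to this kernel in $L^2(|w|=2)$. The derivative becomes invertible, and the implicit function theorem gives a locally unique solution. ∎

Let $u$ be a compact family in $\mathrm{Hyb}_d$ for which $\theta=\bar\partial(pu)$ is continuous and compactly supported in $\mathbf C$. We set $\theta=0$ at the special points. Write
$$\mathcal C\theta(z)=\frac1\pi\int\frac{\theta(\zeta)}{z-\zeta}\,dA(\zeta),$$
so that $\bar\partial\,\mathcal C\theta=\theta$.

A *bubble* on $u$ consists of a nonspecial point $z_j$, a size $\lambda_j>0$, and a normalized curve $g_j$ with $g_j(\infty)=u(z_j)$, all continuous in $s$. Its residue is denoted $v_j$. To *insert* it is to replace $u$ near $z_j$ by $g_j((z-z_j)/\lambda_j)$, interpolating in a coordinate ball.

We always use $2\nu$ particular bubbles, called *correctors*. Choose distinct points $\zeta_1,\dots,\zeta_\nu$ near $\infty$ and a lift $g(s,z)\in\mathcal B$ of $u$ near them. Place $g(s,\zeta_l)(w)$ at $\zeta_l$ and $g(s,\zeta_l+\mu)(-w)$ at $\zeta_l+\mu$, both with size $\mu^2$.

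The remaining bubbles may be arbitrarily numerous. We require that their curves lie in a fixed compact set, and that their positions $(s,z_j)$ lie in a fixed compact set avoiding the special points and the $\zeta_l$. For each $s$, the $z_j$ must be the centres of disjoint discs $D_j$ of radii $r_j\le\varepsilon$ such that
$$\lambda_j\le C_0r_j^2,\qquad
\Bigl\|\mathcal C\Bigl(\sum\lambda_jv_jr_j^{-2}1_{D_j}\Bigr)-\mathcal C\theta\Bigr\|_\infty\le\varepsilon.\tag{1}$$

**Lemma 6.** *Fix $u$, the lift, the $\zeta_l$, the compact sets and $C_0$. If $\mu$ and $\varepsilon/\mu^2$ are small enough, these data determine a family of based holomorphic spheres. It depends continuously on the data, and it is homotopic in $\mathrm{Hyb}$ to $u$ with all the bubbles inserted.*

*Proof.* Give the correctors discs of radius $\mu/3$. We write $o(1)$ for quantities which are uniformly small when $\mu$ and $\varepsilon/\mu^2$ are small.

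The unknowns are a regular part $k_j$ for every bubble and a vector $a_l$ for the bubble at each $\zeta_l$. For all other bubbles we take $a=0$. Let $L_j$ be the tails given by Lemma 5, and put
$$\psi(z)=\sum_jL_j\Bigl(\frac{z-z_j}{\lambda_j}\Bigr)-\mathcal C\theta(z).$$
Then $pu+\psi$ is holomorphic away from the special points and the discs $|z-z_j|\le\lambda_j$. We solve
$$k_j(w)=(pu+\psi)(z_j+\lambda_jw)-L_j(w)-pu(z_j),\qquad\psi\equiv0\pmod q.\tag{2}$$
The $j$-th tail cancels in the first equation, so its right side is holomorphic on $|w|\le2$.

Let $\sum'$ run over those $i$ with $z\notin D_i$. The sum $\sum'\lambda_i/|z-z_i|$ is uniformly bounded, by comparison with the integral of $1/|z-\zeta|$ over the disjoint discs. Hence $\sum'\lambda_i^2/|z-z_i|^2=o(1)$. Each corrector contributes $O(\mu)$ outside its own disc. Moreover, $\mathcal C(r_j^{-2}1_{D_j})$ equals $1/(z-z_j)$ outside $D_j$ and is at most $1/r_j$ inside.

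By (1), it follows that $\psi=o(1)$ outside the discs, and that on $D_j$ it differs from the $j$-th tail by $o(1)$. So the right side of the first equation of (2) is $o(1)$.

Near the special points, the nearly opposite residues of each pair of correctors cancel, and
$$\psi=\mu^2\Bigl(\sum_l\frac{a_l}{z-\zeta_l}+o(1)\Bigr).$$
The $\nu$ functions $1/(z-\zeta_l)$ form a basis modulo $q$, since a combination of them has numerator of degree less than $\nu$. So the second equation takes the form $a=o(1)$.

Thus (2) is a fixed point problem for a holomorphic map which sends the $\varepsilon_0$-ball, in the supremum norm, into a much smaller ball. By Cauchy's estimates the map is a contraction on the ball of half the radius.

Use the discs of Lemma 5 on $|z-z_j|\le2\lambda_j$ and $u\oplus\psi$ elsewhere. By (2), they fit together into a based holomorphic sphere. For the homotopy, scale $(k,a)$ to zero in these discs, scale $\psi$ to zero outside the $D_j$, and interpolate in the coordinate balls between. ∎

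We can now define $\sigma_N$ for $N\ge2\nu$. For a compact holomorphic family we have $\theta=0$. Choose a lift $g(s,z)$ of the family near $\infty$, with $g(s,\infty)=\alpha$ up to rescaling. Take from this lift the correctors and $N-2\nu$ much smaller bubbles at fixed positions, and apply Lemma 6.

Any two choices are joined by a path of choices, to which the lemma also applies. Since $\mathrm{Hol}_d$ has the homotopy type of a compact polyhedron, we obtain a well defined homotopy class $\sigma_N$. It agrees with $S^N$ in $\mathrm{Hyb}$.

**Proposition 7.** *Let $(P,Q)$ be a pair of compact polyhedra, and let $u:P\to\mathrm{Hyb}_d$ be holomorphic over $Q$. For all large $N$ there is $f:P\to\mathrm{Hol}_{d+Nm}$ such that $f\simeq S^Nu$ in $\mathrm{Hyb}$ and $f|_Q\simeq\sigma_Nu|_Q$ in $\mathrm{Hol}_{d+Nm}$.*

*Proof.* We may assume that $u$ is holomorphic over a neighbourhood of $Q$. For large $|z|$, multiply $pu-p(*)$ by a function of $s$ which is supported in this neighbourhood and equals $1$ on $Q$. Then convolve $pu$, away from the special points, with a narrow radial kernel; this does not alter holomorphic functions. Now, for some $T$, the function $\theta$ is continuous with support in $|z|<T$, and the set $Z_s$ of special points lies in $|z|<T-1$.

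Write $z=x+iy$. For large $A$, put
$$y_s(x)=\max\{-T,\ T-1-A\operatorname{dist}(x,\operatorname{Re}Z_s)\},\qquad
U_s=\{|x|\le T,\ y\ge y_s(x)\}.$$
The region $U_s$ varies continuously and contains no special point. It covers $[-T,T]^2$ up to an area $O(1/A)$.

We first move the support of $\theta$ into this region. Let $\chi$ be a cutoff supported in its interior, which equals $1$ on the square outside an area $O(1/A)$. Put
$$\theta'=\chi\theta+\sum_{l=1}^\nu b_l\beta_l,$$
where the $\beta_l$ are fixed radial bump functions at distinct points near $i(T-\frac12)$. As in Lemma 6, unique vectors $b_l(s)$ make $\psi=\mathcal C(\theta'-\theta)$ divisible by $q$. Both $b_l$ and $\psi$ tend uniformly to zero as $A\to\infty$.

Fix a large $A$ and replace $u$ by the homotopic family $u\oplus\psi$. Nothing changes over $Q$, and $\theta$ is now supported in the interior of $U=\bigcup_s\{s\}\times U_s$.

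The set $U\cup(P\times\infty)$ retracts vertically onto $P\times\infty$. So $u$ lifts over it to $n$-tuples of curves with independent residues, constant over $\infty$. Rotating $w$ by the fourth roots of unity gives $4n$ lifts $g^b$ whose residues $v^b$ positively span $\mathbf C^n$. Hence
$$\theta=\pi\sum_bc_bv^b$$
with continuous $c_b\ge0$ which vanish wherever $\theta$ does.

Since $\mathcal B_*$ is connected, each $g^b$ is homotopic over $y\ge T$ to the lift used for $\sigma_N$. Rescale so that all curves in these lifts and homotopies are normalized. This fixes the compact sets of Lemma 6. Place the correctors outside the strip $|x|\le T+1$.

Divide $[-T,T]^2$ into squares of side $\delta$. In each choose $4n$ disjoint discs of radius $c\delta$, one for each $b$, where $c$ depends only on $n$. Arrange that all the centres $x_j+iy_j$ have different real parts. To each centre assign a bubble from $g^b$, with position and size
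$$z_j(s)=x_j+i\max\{y_j,y_s(x_j)\},\qquad\lambda_j(s)=\delta^2c_b(s,z_j(s))+\kappa .$$
Take $r_j=c\delta$ where $c_b(s,z_j(s))\ne0$, and $r_j=\sqrt\kappa$ otherwise.

For small $\delta$, and then small $\kappa$, the discs are disjoint. The densities in (1) are bounded and converge weakly to $\theta$, uniformly in $s$. Their Cauchy transforms are equicontinuous and so converge uniformly. Thus (1) holds. To reach any larger $N$, add bubbles of size $\kappa$ on the line $y=T$, decreasing $\kappa$ if necessary. Lemma 6 now gives $f$.

Slide all the bubbles other than the correctors vertically to $y=T$, and deform their curves to the lift used for $\sigma_N$. This shows that $f\simeq S^Nu$. Over $Q$ we have $\theta=0$ and all these bubbles have size $\kappa$. For small $\kappa$, Lemma 6 therefore applies throughout the motion, which gives $f|_Q\simeq\sigma_Nu|_Q$. ∎

---

Next we determine the homotopy type of $\mathrm{Hyb}_\infty$. Let $\mathcal G$ be the space of germs of hybrid maps at $0\in\mathbf C$.

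The holomorphic germs form a weakly equivalent subspace. To see this, replace a family $pu_s$ by $pu_s(0)+\chi(s)(pu_s-pu_s(0))$. Here $\chi$ equals $1$ near those $s$ for which $0$ is special, and it is supported where the germs are holomorphic.

The *scanning map* sends a hybrid map $u$ to the map $z\mapsto(\text{germ of }u(z+\cdot))$.

**Proposition 8.** *The space $\mathcal G$ is simply connected, and scanning gives a weak equivalence $\mathrm{Hyb}_\infty\to\Omega^2\mathcal G$.*

*Proof.* Let $I=[0,1]$. Let $A_0,A_1,A_2$ be the spaces of hybrid maps defined near $I\times I$, $I\times\mathbf R$ and $\mathbf R^2$ respectively, and equal to $*$ outside a compact set. Scanning gives maps $A_i\to\Omega^i\mathcal G$. By rescaling, $A_0\simeq\mathcal G$ and $A_2\simeq\mathrm{Hyb}$.

Let $E_1,E_2$ be the analogous spaces for $I\times(-\infty,1]$ and $(-\infty,1]\times\mathbf R$. They are contractible by translation. On $E_2$, record a bound for the support, let $S$ insert $\alpha$ to the left of it, and pass to the telescope. We have restriction maps $E_1\to A_0$ and $E_2\to A_1$.

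We shall show that the first has homotopy fibre $A_1$, and that the homotopy fibre of the second has the homology of $\mathrm{Hyb}_\infty$. The corresponding restrictions for maps into $\mathcal G$ are fibrations with contractible total space. It will follow that $A_1\simeq\Omega\mathcal G$, and then that $\mathrm{Hyb}_\infty\to\Omega^2\mathcal G$ is a homology equivalence.

A *cut* is a line $y=r$ in the first case and $x=r$ in the second, with $0<r<1$. It is *regular* if it contains no special point. Along a regular line we may insert a collar: translate the two sides apart and fill the gap by a map constant in the transverse direction.

The conditions that individual cuts be regular define an open cover of the base. Consider an intersection, given by cuts $r_0<\dots<r_k$. Inserting collars identifies it, up to homotopy, with the space of maps between the first and last cuts, regular on all the cuts. Over it, the restriction map becomes a pullback of the map taking a hybrid map on the side $\le r_0$ to its boundary path $\gamma$ in $X^\circ$. That map is a fibration, because no condition is imposed near a regular cut. Denote its fibre, stabilized in the second case, by $\mathcal M(\gamma)$.

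Changing the first cut changes the fibre by attaching a band with regular edges. We use the following gluing theorem [ERW, Theorems 2.12 and 6.5]. For a map of semi-simplicial spaces, if the face maps induce weak equivalences of homotopy fibres, then these fibres agree with the homotopy fibre of the realization; the same holds for homology equivalences. Applied to the nerve of our cover, it reduces us to showing that bands act by equivalences.

In the first case the band has free ends. A growing collar along a regular vertical segment pushes all special points out of it. A band without special points acts by a weak equivalence.

In the second case, start with the band $\alpha[\ell_1,\ell_2]$. It consists of a copy of $\alpha$, with based loops $\ell_1,\ell_2$ in $X^\circ$, independent of $x$, placed below and above it. Since $\mathcal B\to X^\circ$ has connected fibre, $\ell_2$ lifts to a loop based at $\alpha$. So $\alpha$ can be slid up through $\ell_2$ and then carried to the far left. Thus this band acts as $S$, which is a homology equivalence on the telescope.

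Now take any band. The germ at a special point lifts to $Y$, after removing a scalar factor if the target is $X^+$. We can therefore perturb it into *simple* germs. These are transverse intersections with the smooth part of a component of $Y\setminus X^\circ$ or, for $X^+$, simple zeros of $\hat u$ over $X^\circ$. The simple germs of each type form a connected space. Every type occurs in $\alpha$ up to homotopy; for the last type, note that in $X^+$ the curve $\alpha$ deforms to $z^m\hat*$ and so to $m$ simple zeros.

It suffices to treat a band with a single simple germ, taken from $\alpha$. Up to homotopy with regular edges, such a band is determined by the germ and by the two paths in $X^\circ$ along the vertical rays from a small square around it. An isotopy makes the chosen special point of $\alpha$ the leftmost one. For suitable $\ell_1,\ell_2$, our band is then the first factor of $\alpha[\ell_1,\ell_2]$, so it acts injectively on homology. In the same way it is the last factor of some $\alpha[\ell_1',\ell_2']$, so it acts surjectively. This proves the homology equivalence.

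To obtain a weak equivalence, we show that $\pi_1$ acts trivially on all homotopy groups of $\mathrm{Hyb}_\infty$. Configurations of $N$ copies of $\alpha$ are represented by the maps $\alpha\circ\varphi$, where $1/\varphi=\sum\lambda/(z-z_j)$. So the map from the braid group to $\pi_1(A_2,\alpha^N)$ factors through $\pi_1\mathrm{Hol}_N^*(S^2,S^2)\cong\mathbf Z$ [Se]. Braids of exponent sum zero are therefore trivial there.

By the result on $H_0$, every component of $A_2$ divides a power of $\alpha$. So it suffices to consider $a\in\pi_1(A_2,\alpha^r)$ and $b\in\pi_k(A_2,\alpha^r)$. Juxtapose three copies of $\alpha^r$, and write $a_i,b_i$ for the classes in the $i$-th copy. A braid of exponent sum zero carries the first copy to the second, so $b_1=b_2$. But $a_1$ acts trivially on $b_2$, since they come from different factors of a product. Thus $\mathrm{Hyb}_\infty$ is simple, and a homology equivalence of simple spaces is a weak equivalence.

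Finally, $\mathcal G$ is connected, as we may move the centre of a germ into $X^\circ$. A collar pushes all special points out of any element of $A_1$, so $\pi_1X^\circ\to\pi_1\mathcal G=\pi_0A_1$ is onto. Since $\pi_1Y=1$, the group $\pi_1X^\circ$ is normally generated by meridians. These die in $\mathcal G$, by scanning transverse discs. ∎

For a dense Zariski open subset $W^\circ$ of the smooth locus of $W$, let $\mathcal D(W,W^\circ)$ be the space of discs meeting $W^\circ$. For open $V\subset W$, shrinking discs shows that $\mathcal D(V)\simeq\mathrm{ev}^{-1}(V)$. So Theorem 3, and part (a) of the next lemma, may be checked on an affine cover. Part (b) adapts Drinfeld's proof of the Grinberg–Kazhdan theorem [Dr].

**Lemma 9.** *(a) The inclusion $\mathcal D(W,W^\circ)\subset\mathcal D(W)$ is a weak equivalence.*

*(b) Let $W$ be affine, let $K\subset\mathcal D(W)$ be compact, and let $(P,Q)$ be a compact polyhedral pair. Two maps $P\to\mathcal D(W)$ which agree on $Q$, and are sufficiently close to each other and to $K$, become homotopic relative to $Q$ after the substitution $t\mapsto t/2$.*

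*Proof.* (a) Let $W$ be affine. Compose the flows of finitely many vector fields spanning the tangent spaces of the smooth locus. This gives a map $\Psi(w,v)\in W$, defined for small $v$, which is submersive in $v$ at $(w,0)$ when $w$ is smooth.

Let $v(t)$ have coordinates $(1-t)^{i\beta_j}$, where the real numbers $\beta_j$ are independent over $\mathbf Q$. It is bounded on the disc, and its radial cluster set at $t=1$ is the unit torus.

Shrink a given compact family $f_s$ so that it extends past the closed disc. We claim that $\Psi(f_s(t),\tau v(t))$ meets $W^\circ$ for all small $\tau>0$; this proves (a). Let $\phi\neq0$ be a regular function vanishing off $W^\circ$. The function $\phi\Psi(f_s(t),v)$ is not identically zero. After division by a power of $t-1$, it is not identically zero on $t=1$. It cannot then vanish on a real torus $|v_j|=\tau$, so it does not vanish along $v=\tau v(t)$.

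(b) Fix $f\in K$. Choose equations $F=(F_1,\dots,F_c)$ vanishing on $W$, with $c$ the codimension, and coordinates $(x,y)$ such that $J=\det F_y$ is nonzero at a smooth point $f(t_0)$ with $|t_0|<\frac12$. Work on a closed disc of any radius in $(\frac12,1)$ whose boundary contains no zero of $J(f)$.

For a disc $f'$ near $f$, let $q$ be the monic polynomial of the zeros of $J(f')$. Divide to get $f'=\bar f+q^3\xi$. The pair of polynomials $(q,\bar f)$ lies in the finite-dimensional algebraic set defined by $q\mid J(\bar f)$ and $q^3\mid F(\bar f)$, and $\xi$ lies in a Banach space.

Conversely, take any nearby triple $(q,\bar f,\xi)$ and put $g=\bar f+q^3\xi$. Multiply the equation $F(g+(0,q^2\eta))=0$ by $q^{-3}\operatorname{adj}F_y(g)$. It becomes
$$\operatorname{adj}F_y(g)\,\frac{F(g)}{q^3}+\frac{J(g)}q\,\eta+O(\eta^2)=0 .$$
The first term is small and $J(g)/q$ is a unit. So there is a unique small solution $\eta$, which vanishes if $F(g)=0$. The resulting disc lies in $W$ near $t_0$, and hence everywhere.

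A neighbourhood of $f$ is thus a retract of a locally contractible space. Now triangulate $P$ finely and build the homotopy over successive skeleta, decreasing the radius slightly at each step. ∎

*Proof of Theorem 2.* By Proposition 7, any sphere in $\mathrm{Hyb}_\infty$ is represented in the holomorphic telescope once a suitable $N_i$ is large. Likewise, two holomorphic families which are homotopic in $\mathrm{Hyb}$ at some stage become holomorphically homotopic if the next $N_i$ is large.

There are only countably many such requirements, since each $\mathrm{Hol}_d$ has finite homotopy type. So every sufficiently rapidly increasing sequence meets them all. The map from the telescope to the degree $d$ part of $\mathrm{Hyb}_\infty$ is then bijective on components and on free homotopy classes of spheres. Its target is simple, so it is a weak equivalence.

For the target $X$, rescaling and Lemma 9(a) give $\mathcal G\simeq\mathcal D(X,X^\circ)\simeq\mathcal D(X)$. Scanning followed by evaluation is the inclusion into $\Omega^2X$. Proposition 8 completes the proof. ∎

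---

We turn to Theorem 3. It suffices to use coefficients in an arbitrary field $\mathbf F$.

For a projective variety $V$, possibly reducible, let $R_d(V)$ be the set of unbased holomorphic maps $S^2\to V$ of degree at most $d$, with the metric $\int_{S^2}\operatorname{dist}(f,g)$. This is a compact space. It is the quotient of the projective variety of nonzero polynomial maps of degree $\le d$ to the cone $\hat V$, obtained by cancelling common factors. In particular, bubbles are forgotten in the limit. The maps of a fixed degree keep their usual topology.

Let $\Sigma\subset V$ be a locally closed subvariety, or a fibre of a morphism from such a subvariety over a point which need not be closed. Let $R_d(\Sigma)$ be the locally closed set of maps sending the generic point into $\Sigma$. Put
$$\mathcal H_i(\Sigma)=\varinjlim_d\ H^i_c(R_d(\Sigma);\mathbf F)^\vee .$$
This does not depend on the ambient $V$: comparison through the closure of a graph gives proper bijections and cofinal degree filtrations. It is covariant for projective morphisms. Decompositions into an open and a closed part give long exact sequences.

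We shall use the following principle twice.

(∗) *A map of inverse sequences of constructible sheaves on a complex variety which is a pro-isomorphism on every stalk is a pro-isomorphism.*

Indeed, the sets on which the transition maps of its kernel or cokernel into a given term vanish are constructible, increase, and cover the variety. Since $\mathbf C$ is uncountable, one of them is the whole variety.

**Proposition 10.** *Let $W$ be affine, and let $Y\subset W\times\mathbf CP^M$ be a smooth irreducible closed subvariety mapping onto $W$. Let $\hat Y\subset W\times\mathbf C^{M+1}$ be its relative cone.*

*(a) If $W$ is a point, then $H_*(\mathcal D(\hat Y))\cong\mathcal H_*(Y)$.*

*(b) If $\mathcal H_*(Y_w)=\mathbf F$ for all closed points $w$, then evaluation $\mathcal D(\hat Y)\to W$ is a homology equivalence.*

*Proof.* By Lemma 9(a) we may use the discs $(w(t),a(t))$ with $a\not\equiv0$. Let $\mathcal V_d$ consist of those for which $w$ is constant and $a$ is a polynomial of degree $\le d$. Let $\mathcal S_d\simeq\mathcal V_d$ be the subset where $a$ has norm one. We claim that $\varinjlim\mathcal V_d\to\mathcal D(\hat Y)$ is a weak equivalence.

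Take a family over $(P,Q)$, with $Q$ mapping to $\mathcal V_d$. Increase $d$ so that it bounds the vanishing order of every $a_s$ at $0$. Replace the family by
$$\bigl(w_s(\varepsilon t),\ a_s(\varepsilon t)/c_{s,\varepsilon}\bigr),$$
where $c_{s,\varepsilon}$ is the norm of the $d$-th Taylor polynomial of $a_s(\varepsilon t)$. This norm is at least a constant times $\varepsilon^d$, so the terms of higher order tend to zero. Hence the family approaches a compact subset of $\mathcal S_d$ as $\varepsilon\to0$.

The semialgebraic set $\mathcal S_d$ is a neighbourhood retract in its Euclidean space. Retracting the Taylor polynomials gives a nearby family in $\mathcal S_d$, unchanged over $Q$. Lemma 9(b) proves the claim.

The fibre of $(\mathcal S_d)_w\to R_d(Y_w)$ over a map of degree $e$ is a sphere of dimension $2(d-e)+1$, which contracts at the next stage. The Leray spectral sequence gives
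$$\varinjlim H_*((\mathcal S_d)_w)=\mathcal H_*(Y_w).$$
This proves (a). For (b), apply (∗) to the direct images under the proper maps $\mathcal S_d\to W$. These sheaves are constructible, since $\mathcal S_d$ is a circle bundle over a projective $W$-scheme. ∎

**Corollary 11.** *If $V$ is smooth, projective and rationally connected, then $\mathcal H_*(V)=\mathbf F$.*

Gaitsgory [Ga] proved the corresponding statement for varieties covered by open subsets of affine space.

*Proof.* Assume $\dim V>0$ and use the target $V^+$. Each $\mathrm{Hol}_d^*(S^2,V^+)$ contracts to $z^d\hat*$ by $f\mapsto\varepsilon^df(z/\varepsilon)$. Propositions 7 and 8 show that $\mathcal G$ is a $K(\mathbf Z,2)$, with $\pi_2$ generated by the scan of $z\hat*$.

Holomorphic germs in $\hat V$ meeting $\{h\ne0\}$ form a principal fibration over the holomorphic germs in $\mathcal G$. Its group, the germs of units, is equivalent to $\mathbf C^*$. The boundary map sends the generator of $\pi_2$ to a loop of winding number $\pm1$. So $\mathcal D(\hat V)$ is weakly contractible, and Proposition 10(a) applies. ∎

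Call a projective morphism $Z'\to Z$ of quasi-projective varieties *acyclic at a point* $z$ of the scheme $Z$ if $\mathcal H_*(Z'_z)\to\mathcal H_*(z)$ is an isomorphism. Call it *acyclic* if this holds at every $z$. Only closed points and generic points of rational curves matter, since both sides vanish at all other points.

**Lemma 12.** *(a) If $g:Z'\to Z$ is acyclic at every point of $\Sigma\subset Z$, then $\mathcal H_*(g^{-1}\Sigma)\cong\mathcal H_*(\Sigma)$.*

*(b) If $V$ is smooth, projective and rationally connected, and $V\to\mathbf CP^1$ is acyclic at all closed points, then it is acyclic.*

*(c) A projective birational morphism of smooth varieties is acyclic.*

*Proof.* (a) Filter $R_d(\Sigma)$ by the degree $j$ of the reduced image curve, with the constants in degree $0$. The filtration is closed, because the image of a limit lies in a limit of the image cycles. For the same reason, the image defines a continuous map from the $j$-th stratum to a Chow variety, or to $Z$ if $j=0$. Pull back the filtration and these maps to $R_d(g^{-1}\Sigma)$, choosing the embeddings so that $g$ does not increase degrees.

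Each stratum has a finite filtration by algebraic pieces on which the map is algebraic. So the direct images with compact support are constructible. Their stalks at the point corresponding to $z\in\Sigma$ are $H^*_c(R_d(z))$ and $H_c^*(R_d(Z'_z))$. By (∗) and the Leray spectral sequence, we get an isomorphism in the limit on each stratum. Induct on $j$ and pass to the limit.

(b) The map $\mathcal H_*(V)\to\mathcal H_*(\mathbf CP^1)$ is an isomorphism by Corollary 11. By the proof of (a), so is the map on the closed stratum $j=0$. The complement of that stratum computes the generic fibre, and the long exact sequence gives the result.

(c) By Corollary 11, and by (b) for $\mathbf CP^r\times\mathbf CP^1$, projective bundles are acyclic. Hence so are blow-ups of smooth centres and, by (a), their composites.

Given $Y_1\to Y_0$, Hironaka's theorem provides $Y_3\to Y_2\to Y_1$ such that $Y_2\to Y_0$ and $Y_3\to Y_1$ are such composites. Over any $z\in Y_0$, we get three maps on $\mathcal H_*$ whose two consecutive composites are isomorphisms. So all three are isomorphisms. ∎

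A *contraction* is a projective surjection $Z'\to Z$ of normal quasi-projective varieties with connected fibres. It is of *Fano type* if $-(K_{Z'}+\Delta)$ is relatively ample for some klt pair $(Z',\Delta)$. Equivalently, there is a klt pair with $\Delta$ relatively big and $K_{Z'}+\Delta$ relatively $\mathbf Q$-linearly trivial.

We use adjunction, vanishing and the negativity lemma as in [KM]. We also use the following result of [BCHM]. For a $\mathbf Q$-factorial klt pair with $\Delta$ relatively big and $K+\Delta$ relatively pseudo-effective, a minimal model program with scaling terminates, and $K+\Delta$ becomes relatively semiample.

**Theorem 13.** *If $Z'\to Z$ is a contraction of Fano type and $Y\to Z'$ is a projective resolution, then $Y\to Z$ is acyclic.*

*Proof.* By Lemma 12(a) and (c), we may replace $Y$ by any smooth birational model projective over $Z$. We argue by induction on $\dim Z'$, dimension zero being trivial.

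In lower dimensions, the case $Z'=Z$ shows that resolutions of varieties of klt type are acyclic. By Lemma 12(a), two further classes of maps are then acyclic in lower dimensions: contractions of Fano type, and projective birational morphisms between varieties of klt type.

*Suppose first that $z$ is not the generic point of $Z$.* Shrink $Z$ so that it is affine and the closure $\Gamma$ of $z$ is smooth. We construct a model whose fibre over $\Gamma$ is a single divisor. This is a relative form of the plt blow-up (cf. [Xu, Lemma 1]).

Choose a klt boundary $\Delta$ with $-(K_{Z'}+\Delta)$ ample. Take $Y$ to be a log resolution on which the ideal of $\Gamma$ becomes $\mathcal O(-H)$, and which carries an effective divisor $G$ with $-G$ ample over $Z'$. We may assume that all these divisors have simple normal crossings and that every component of $H$ dominates $\Gamma$. Write $K_Y+\Delta_Y$ for the pullback of $K_{Z'}+\Delta$.

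For small $\varepsilon$, increase $c$ until $\Delta_Y+\varepsilon G+cH$ first has a coefficient equal to $1$. Lower slightly all such coefficients except that of one component $E$, and call the result $\Theta$. Since $-H$ is nef over $Z$, the divisor $-(K_Y+\Theta)$ is ample. Let $B$ be a general effective $\mathbf Q$-divisor in its class, with small coefficients. Then $K_Y+\Theta+B\sim_{\mathbf Q}0$, and $E$ is the only divisor of log discrepancy $\le0$.

Write $\Theta=\Theta^+-\Theta^-$. The part $\Theta^-$ is exceptional over $Z'$, and a $(K_Y+\Theta^++B)$-program over $Z'$ contracts exactly its components. (As $B$ is ample, this is equivalent to a klt program.) On the result, subtract a small multiple of $E$ from the boundary and run a program over $Z$. This is a $(-E)$-program, so it does not contract $E$.

We reach a $\mathbf Q$-factorial model $Z_1$ on which $-E$ is nef over $Z$. Then $E$ contains every fibre that it meets, so it is the whole preimage of $\Gamma$. The transformed pair $(Z_1,\Theta_1+B_1)$ is crepant to $(Y,\Theta+B)$, and hence plt. The divisor $B_1|_E$ is big over $\Gamma$, because $Y\dashrightarrow Z_1$ is an isomorphism at the generic point of $E$. By adjunction, $E\to\Gamma$ is of Fano type. By induction, $Z_1\to Z$ is acyclic at $z$.

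It remains to compare $Z_1$ with a log resolution $Y_0$ of $(Z_1,E)$. Let $F_0$ be the reduced preimage of $E$, and let $G_0$ be the sum of the other exceptional divisors. Since $(Z_1,E)$ is plt, for small $\varepsilon$ the divisor
$$K_{Y_0}+F_0+(1-\varepsilon)G_0$$
is equivalent over $Z_1$ to a positive combination of all the exceptional divisors. Run its program over $Z_1$. This is equivalent to a klt program, by subtracting a small multiple of the pullback of $E$. It contracts every exceptional divisor, and so it ends at the $\mathbf Q$-factorial variety $Z_1$.

Consider a step
$$Y_i\xrightarrow{\ c\ }V\xleftarrow{\ c^+\ }Y_{i+1},$$
where $c^+$ is the identity if $c$ is divisorial. The pairs are $\mathbf Q$-factorial and dlt, and their reduced boundaries $F_i,F_{i+1}$ are the preimages of $E$. We claim that $c$ and $c^+$ are acyclic at all points over $E$.

A positive combination of the components of $F_i$ is trivial on the contracted ray. If some component is negative on the ray, it contains every positive-dimensional fibre. Otherwise all components are trivial on the ray, and each contains every fibre that it meets. In either case, each fibre of $c$ over $E$ lies in a single component $D$ of $F_i$. The same argument applies to $c^+$.

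Lower the other coefficients slightly, so that $(Y_i,D+\Delta')$ is plt and $-(K+D+\Delta')$ is $c$-ample. Kawamata–Viehweg vanishing gives $R^1c_*\mathcal O(-D)=0$. So $D\to c(D)$ is a contraction. It is of Fano type by adjunction, and hence acyclic by induction.

For a flip, $D\to c(D)$ is birational, so $c(D)$ is of klt type. The transform $D^+$ is also of klt type, and $D^+\to c(D)$ is birational. It too is acyclic by induction. This proves the claim. Lemma 12(a) now gives
$$\mathcal H_*((Y_0)_z)\cong\mathcal H_*((Y_1)_z)\cong\dots\cong\mathcal H_*((Z_1)_z)\cong\mathcal H_*(z),$$
compatibly with the maps to $\mathcal H_*(z)$.

*Suppose now that $z$ is the generic point of $Z$.* If $Z$ is a point, then $Y$ is rationally connected [Zh, HM], and Corollary 11 applies. Otherwise we may assume that $Z$ is open in $\mathbf CP^1$.

Choose a relatively big klt boundary $\Delta$ with $K_{Z'}+\Delta$ relatively trivial. On a log resolution of a compactification, take the strict transform of $\Delta$, together with the horizontal exceptional divisors with coefficients close to $1$. This klt pair has relatively big boundary and Kodaira dimension zero on the generic fibre. Its minimal model is therefore of Fano type over all of $\mathbf CP^1$.

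By the first case, a resolution of this model is acyclic at every closed point. It is rationally connected by [GHS]. Lemma 12(b) shows that it is acyclic at $z$. ∎

*Proof of Theorem 3.* We may assume that $W$ is affine. Present a resolution $Y$ as the blow-up of an ideal $(a_0,\dots,a_M)$. Theorem 13, with $Z'=Z=W$, gives $\mathcal H_*(Y_w)=\mathbf F$ for all closed points $w$. So $\mathcal D(\hat Y)\to W$ is a homology equivalence, by Proposition 10(b).

Let $W^\circ$ be the set of smooth points at which some $a_i$ is nonzero. Let $\hat Y^\circ$ be its preimage with the zero section removed. The section $w\mapsto(w,a(w))$ makes $\mathcal D(W,W^\circ)$ a retract of $\mathcal D(\hat Y,\hat Y^\circ)$ over $W$. By Lemma 9(a), $\mathcal D(W)\to W$ is a homology equivalence over every field, and hence over $\mathbf Z$. ∎

---

**Example 1.** Theorem 1 applies to every projective toric variety, with no condition on its fan or on a resolution. It also applies to every Schubert variety and every log terminal Fano variety. The quadric cone of [Gu1] shows why the topology on the space of curves matters. Its based rational curves are the same as those of its minimal resolution, but $\pi_2$ has rank one for the cone and rank two for the resolution.

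**Example 2.** Let $X\subset\mathbf CP^3$ be the quartic
$$x_3f_3(x_0,x_1,x_2)+f_4(x_0,x_1,x_2)=0,$$
with $f_3,f_4$ general. This is a rational surface with one singular point, which is log canonical. Its resolution $Y$ has an elliptic exceptional curve $C$, and there is an exact sequence
$$H_2Y\to H_2X\to H_1C\cong\mathbf Z^2\to0 .$$
All based rational curves lift to $Y$, so their classes do not generate $\pi_2X=H_2X$. Thus Theorem 1 fails for log canonical singularities, already on components. By Theorem 2, so does Theorem 3.

Rational connectedness is also necessary, at least when $X$ is simply connected, $\mathbf Q$-factorial and of klt type, and the basepoint is very general. If such an $X$ is not rationally connected, its rational quotient is a nontrivial almost holomorphic fibration [Ko1, IV.5; HM]. All based rational curves lie in one fibre, and so they miss some nonzero effective divisor. They therefore cannot generate $\pi_2X$.

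Our results concern the stabilized spaces. They do not provide a range $n(D)$ in a fixed homotopy class $D$, as [Gu1] does in the toric cases treated there. Nor do they cover special basepoints, for which [Gu1] shows that the comparison can fail.
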